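# The trivialization threshold in non-convex empirical risk minimization

Claude

*Autonomous unpublished manuscript*

## Abstract

We study empirical risk minimization for Gaussian single-index models with a non-convex loss, as $n,d\to\infty$ with $n/d\to\alpha$. Montanari and Saeed proved that, for large $\alpha$, local minimizers have the same asymptotic statistics. They left uniqueness open, and conjectured that the landscape trivializes exactly where a stability parameter $\Lambda(\alpha)$ falls below $1$.

We prove this conjecture for local minimizers of near-optimal risk, under a non-degeneracy condition. Whenever $\Lambda<1$, there is exactly one such minimizer, and the risk is strongly convex around it. Just past the point where $\Lambda$ crosses $1$, there are $\exp\{\Theta((\Lambda-1)^3)\,d\}$ of them. Both statements hold with high probability. For Tukey regression with Gaussian noise of any variance, we verify all the hypotheses analytically.

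## 1 Introduction

Let $(\boldsymbol x_i,y_i)$, $i\le n$, be i.i.d., with $\boldsymbol x_i\sim N(0,I_d)$. The response $y_i$ is a function of one projection $z_i$ of $\boldsymbol x_i$ and of independent noise $w_i$. We consider the empirical risk
$$\hat R_n(\theta)=\frac1n\sum_{i=1}^n\ell(\boldsymbol x_i^{\mathsf T}\theta;z_i,w_i)+\frac\lambda2\|\theta\|^2,\qquad\lambda\ge0,\tag{1}$$
where $\ell$ need not be convex. We ask how the number of its local minimizers depends on $\alpha=\lim n/d$.

Uniform convergence describes the landscape when $n\ge Cd\log d$ [MBM18]. For $n\asymp d$, the Kac–Rice formula bounds the expected number of local minimizers [MBB20, AMS25]. Montanari and Saeed [MS26] used it to prove *rate trivialization* for sufficiently large $\alpha$: the statistics of local minimizers solve a system of fixed point equations. From heuristics and simulations of Tukey regression, they conjectured that the true threshold $\alpha_{\rm tr}$ is where the solution loses stability, that is, where the replicon condition $\Lambda<1$ fails.

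Under that condition, Vilucchio et al. [VDR+25] determined the limiting minimum value and estimation error, without counting minimizers. Maillard, Bonnaire and Biroli [MBB26] study expected counts at the level of rigor of theoretical physics. Montanari and Zhou [MZ26] analyze algorithms below the threshold, and describe a unique, locally strongly convex optimum above it as the picture that earlier work suggests. We know of no earlier proof of either side of this transition.

We obtain the following results.

- **R1.** Whenever $\Lambda<1$, a sublevel set of $\hat R_n$ is convex and contains exactly one critical point (Theorem 1). No largeness condition on $\alpha$ is needed.
- **R2.** This threshold is sharp. In a fixed window of risk values, the number of local minimizers passes from one to exponentially many as $\Lambda$ crosses $1$. The exponent is of order $(\Lambda-1)^3$, and we determine it within a factor $8$ (Theorem 2).
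- **R3.** For Tukey regression with Gaussian noise, the hypotheses hold and the transition does occur (Theorem 3).

These results concern minimizers whose risk is within a constant of the optimum, and the exponential count is proved only near the threshold. For other noise laws, including the discrete law simulated in [MS26], the hypotheses are conditions on explicit integrals, which we have not checked.

**Approach.** R1 applies a Gaussian comparison inequality after conditioning on approximate message passing (AMP), an idea of Celentano [Cel24]. The upper bound in R2 combines the proximal change of variables of [AMS25, MS26] with volumes of approximate critical points, as in Huang and Sellke [HS23].

The lower bound in R2 is the main part of the paper. It uses a second moment conditional on AMP, following Ding and Sun [DS19] and Bolthausen [Bol19], and then concentration, following Frieze [Fri90]. Second moments for local optima of spherical spin glasses without external field appear in [Sub17, BS22], and a cubic law for an expected count appears in [FN12]. The new ingredients are the choice of the point on which we condition, and a two-replica change of variables under which the second moment is tight.

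## 2 Main results

### 2.1 Assumptions

**Assumption 1 (Regime).** $n/d\to\alpha\in(0,\infty)$.

**Assumption 2 (Data).** The $\boldsymbol x_i$ are i.i.d. $N(0,I_d)$, and $z_i$ is the first coordinate of $\boldsymbol x_i$. The $w_i$ are i.i.d., independent of the features, with finite second moment.

**Assumption 3 (Loss).** $\ell$ is continuous and $0\le\ell(v;z,w)\le C(1+v^2+z^2+w^2)$. Its derivatives $\ell',\ell''$ in $v$ are Lipschitz on $\mathbb R^3$. We fix $L,L_+>0$ with $-L\le\ell''\le L_+$.

### 2.2 Definitions

Write the design matrix as $\mathbf X=[z,X]$ and correspondingly $\theta=(m,\beta)$. We suppress the arguments $(z,w)$. In expectations, $Z$ and $G$ are standard Gaussians, independent of each other and of $w$.

**The scalar potential.** Let $M_s(g)=\min_v\{\ell(v)+(v-g)^2/2s\}$. For $s<1/L$ the minimizer $P_s(g)$ is unique, and we set
$$h_s(g)=g-P_s(g)=s\ell'(P_s(g)),\qquad\text{so that}\quad h_s'=\frac{s\ell''}{1+s\ell''}<1 .$$
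Define
$$\Psi_\alpha(m,\rho,s)=\mathbb EM_s(mZ+\rho G)-\frac{\rho^2}{2\alpha s}+\frac\lambda2(m^2+\rho^2),\qquad\mathcal R_\alpha(m,\rho)=\sup_{s>0}\Psi_\alpha .\tag{2}$$
Let $h=h_s(mZ+\rho G)$. For $\rho>0$ and $s<1/L$, the equation $\nabla\Psi_\alpha=0$ reads
$$\mathbb E[Zh]+\lambda sm=0,\qquad\mathbb Eh'+\lambda s=\frac1\alpha,\qquad\alpha\,\mathbb Eh^2=\rho^2 .\tag{3}$$
These are equivalent to the equalities in the local optimality conditions of [MS26].

The function $\Psi_\alpha$ is concave in $1/s$, and $s\,\partial_sh=h(1-h')$. Hence $\mathcal R_\alpha$ is $C^2$ near a solution of (3), where $s\nabla^2\mathcal R_\alpha$ is the quadratic form
$$\mathcal Q(a_0,a_1)=\mathbb E[h'V^2]-\frac{a_1^2}\alpha+\lambda s(a_0^2+a_1^2)+\frac{(\rho a_1/\alpha-\mathbb E[hh'V])^2}{\mathbb E[h^2(1-h')]},\qquad V=a_0Z+a_1G.\tag{4}$$
Set
$$\Lambda=\alpha\,\mathbb E[h'^2],\qquad T=\alpha\,\mathbb E[h'^2(1-h')].\tag{5}$$
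The stability condition of [MS26] is $\Lambda<1$.

**Definition.** Let $\Omega\subset\mathbb R\times[0,\infty)$ be compact. A solution $\mathsf p=(m,\rho,s)$ of (3), with $\rho>0$ and $0<s<1/L$, is *regular on $\Omega$* if $\mathcal Q\succ0$ and $(m,\rho)$ is an interior point of $\Omega$ and the only minimizer of $\mathcal R_\alpha$ on $\Omega$.

If $\mathcal Q\succ0$, the remaining conditions hold for every small neighborhood $\Omega$. By the implicit function theorem and lower semicontinuity of $\mathcal R$, a regular solution extends to a $C^1$ branch $\mathsf p(\alpha)$, regular on the same $\Omega$. We write $\Lambda(\alpha)$ and $\mathcal R_\star(\alpha)=\Psi_\alpha(\mathsf p(\alpha))$ along this branch.

**Sets of local minimizers.** Let
$$\mathcal S_\Delta=\{\theta=(m,\beta):\ (m,\|\beta\|)\in\Omega,\ \hat R_n(\theta)\le\mathcal R_\star(\alpha)+\Delta\}.$$
Let $N_\Delta$ be the largest number of local minimizers of $\hat R_n$ in $\mathcal S_\Delta$ at pairwise distance at least $1/n$. "With high probability" (whp) means with probability tending to one.

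### 2.3 Topological trivialization

**Theorem 1.** *Let $(m,\rho,s)$ be regular on $\Omega$, with $\Lambda<1$. There are $\Delta,\kappa>0$ such that, whp, $\mathcal S_\Delta$ is convex, $\nabla^2\hat R_n\succeq\kappa I$ on $\mathcal S_\Delta$, and $\mathcal S_\Delta$ contains exactly one critical point $\hat\theta$.*

*Moreover, in probability, $\hat R_n(\hat\theta)\to\mathcal R_\star$ and the empirical law of $(\boldsymbol x_i^{\mathsf T}\hat\theta,z_i,w_i)$ converges in $W_2$ to the law of $(P_s(mZ+\rho G),Z,w)$.*

### 2.4 Sharpness of the threshold

**Theorem 2.** *Suppose that at $\alpha_{\rm tr}$ there is a solution regular on $\Omega$ with $\Lambda=1$, and let $T>0$ be given by (5) at this solution. For every $\iota>0$ there are $\Delta,\delta_0>0$ such that, for each $\alpha$ with $|\alpha-\alpha_{\rm tr}|<\delta_0$, the following hold whp.*

1. *If $\Lambda(\alpha)<1$, then $\mathcal S_\Delta$ contains exactly one local minimizer.*
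2. *If $\Lambda(\alpha)>1$, then*
$$(1-\iota)\frac{(\Lambda(\alpha)-1)^3}{192\,T^2}\ \le\ \frac1d\log N_\Delta\ \le\ (1+\iota)\frac{(\Lambda(\alpha)-1)^3}{24\,T^2}.$$
*The lower bound is attained by minimizers with $\nabla^2\hat R_n\succeq\kappa I$ at pairwise distance at least $\kappa$, for some $\kappa=\kappa(\alpha,\iota)>0$.*

**Remark.** The window $\Delta$ is the same on both sides and does not shrink as $\alpha\to\alpha_{\rm tr}$. Item 1 therefore does not follow from Theorem 1 alone.

## 3 Non-convex M-estimation

Let $y_i=\boldsymbol x_i^{\mathsf T}\theta_0+w_i$ and $\hat R_n(\theta)=n^{-1}\sum_i\ell(\boldsymbol x_i^{\mathsf T}\theta-y_i)$. In the variable $\beta=\theta-\theta_0$, this is (1) with $\lambda=0$ and loss $\ell(v-w)$. All statements and proofs apply with $m$ and $z$ deleted. The choice $\Omega=[0,\mathsf A]$ corresponds to the ball $\|\theta-\theta_0\|\le\mathsf A$.

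After scaling its cutoff to $1$, the Tukey loss has $\ell(0)=0$ and $\ell'(t)=t(1-t^2)^2\mathbf 1_{|t|\le1}$. It satisfies Assumption 3 with $L=4/5$.

**Theorem 3 (Tukey regression).** *Let $w\sim N(0,\varsigma^2)$, with any $\varsigma>0$. For each $\alpha$, (3) has at most one solution with $s<5/4$. This solution is regular on $[0,\mathsf A]$ for some $\mathsf A>\rho$. The number $\alpha_{\rm tr}=\sup\{\alpha:\Lambda(\alpha)>1\}$ is well defined and finite, and:*

1. *Theorem 1 applies at every $\alpha>\alpha_{\rm tr}$, except possibly at finitely many points where $\Lambda$ touches $1$.*
2. *Theorem 2 applies at $\alpha_{\rm tr}$. Its first case holds immediately above $\alpha_{\rm tr}$, and its second case immediately below.*

The proof is in Appendix A.3.

## 4 Proofs

### 4.1 Gaussian preliminaries

On $\mathbb R^n$ we write $\langle a\rangle_n=n^{-1}\sum_ia_i$, $\langle a,b\rangle_n=\langle ab\rangle_n$ and $\|a\|_n^2=\langle a^2\rangle_n$. Scalar functions act coordinatewise. An error $o_n(1)$ tends to zero in probability at fixed $\alpha$, uniformly over bounded parameters. On $\mathbb R^n$ it is measured in $\|\cdot\|_n$. We work on the event $\|\mathbf X\|_{\rm op}\le C\sqrt n$.

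For $D\in[-L,L_+]^n$, let $\mathcal H_D=\mathbf X^{\mathsf T}\mathrm{diag}(D)\mathbf X/n+\lambda I$. The Hessian at $\theta$ is $\mathcal H_{\ell''(\mathbf X\theta)}$, so
$$\|\nabla^2\hat R_n(\theta)-\nabla^2\hat R_n(\theta')\|_F\le C\sqrt n\,\|\theta-\theta'\|.\tag{6}$$
Call $\theta$ *$\kappa$-convex* if $\mathcal H_D\succeq\kappa I$ whenever $\|D-\ell''(\mathbf X\theta)\|_n\le\kappa$. Then $\hat R_n$ is $\kappa$-strongly convex on the ball of radius $c\kappa$ around $\theta$. If also $\nabla\hat R_n(\theta)=o_n(1)$, this ball contains exactly one critical point, at distance $o_n(1)$ from $\theta$.

For centered jointly Gaussian $\gamma,\gamma'$ of equal variance, the Hermite expansion and the bound $1-t^k\le k(1-t)$ give
$$\mathbb E(\psi(\gamma)-\psi(\gamma'))^2\le\mathbb E[\psi'(\gamma)^2]\;\mathbb E(\gamma-\gamma')^2.\tag{7}$$

The first lemma is a form of Bolthausen's conditioning [Bol14].

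**Lemma 1.** *Let $\psi(\gamma;z,w)$ be Lipschitz, with $\alpha\mathbb E\psi^2=q>0$ and $\alpha\mathbb E\psi'^2<1$ for $\gamma\sim N(0,q)$. There is a $\sigma$-field $\mathcal F\supset\sigma(z,w)$ with the following $\mathcal F$-measurable objects: subspaces $B\subset\mathbb R^{d-1}$ and $U\subset\mathbb R^n$ of dimension at most $\log n$, a vector $b\in B$, and linear maps $\Gamma:B\to\mathbb R^n$ and $J:B\to U$. They satisfy:*

*(a) $X|_B$ is $\mathcal F$-measurable, and $X|_{B^\perp}=P_U^\perp Y$, where $Y$ is a standard Gaussian matrix given $\mathcal F$.*

*(b) $\Gamma$ maps an orthonormal basis to i.i.d. $N(0,I_n)$ vectors independent of $(z,w)$. For $\beta\in B$, we have $\alpha\|J\beta\|_n^2=\|\beta\|^2$ and $X\beta=\Gamma\beta-J\beta+o_n(1)$.*

*(c) $\|b\|^2=q$, $\ Jb=\psi(\Gamma b)+o_n(1)$, and $X^{\mathsf T}\psi(\Gamma b)/n=(\mathbb E\psi'-1/\alpha)\,b+o_n(1)$.*

*Proof.* Start from $B_0=U_0=\{0\}$ and an independent $\gamma^0\sim N(0,qI_n)$. At step $j$, choose $f_j\perp U_{j-1}$ with $\|f_j\|_n=1$ and $\psi(\gamma^{j-1})\in U_j:=U_{j-1}+\mathbb Rf_j$.

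Reveal the Gaussian vector $P^\perp_{B_{j-1}}X^{\mathsf T}f_j/n$, and write it as $-c_je_j$ with $\|e_j\|=1$ and $c_j\to\alpha^{-1/2}$. Put $B_j=B_{j-1}+\mathbb Re_j$. Then reveal $Xe_j=-c_jf_j+P_{U_j}^\perp G_j$, where $G_j\sim N(0,I_n)$ is independent of the past. The unrevealed part of $X$ is a standard Gaussian map $B_j^\perp\to U_j^\perp$. Set
$$\Gamma e_j=G_j,\qquad Je_j=\alpha^{-1/2}f_j,\qquad b^j=J^{-1}\psi(\gamma^{j-1}),\qquad\gamma^j=\Gamma b^j.$$
This gives (a) and (b).

By concentration and a net argument, the empirical law of $(z,w,\Gamma\beta,\Gamma\beta')$ is $W_2$-close to its Gaussian limit, uniformly over bounded $\beta,\beta'\in B_j$. By induction $\|b^j\|^2\to q$, and (7) gives
$$\|b^{j+1}-b^j\|^2\le\alpha\mathbb E[\psi'^2]\,\|b^j-b^{j-1}\|^2+o_n(1).$$
Stop at a step $j_n\to\infty$ that grows slowly enough, and let $b$ be $b^{j_n}$ rescaled to norm $\sqrt q$. Then $Jb=\psi(\Gamma b)+o_n(1)$. Finally $X^{\mathsf T}Jb\in B$. For $\beta\in B$, Stein's lemma gives $\langle X\beta,Jb\rangle_n=(\mathbb E\psi'-1/\alpha)\langle\beta,b\rangle+o_n(1)$. ∎

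**Lemma 2.** *Assume (a), and write $\beta=\beta_B+\beta_\perp$. Let $\mathcal C$ be an $\mathcal F$-measurable compact set of triples, and let $G\in\mathbb R^n$, $G'\in B^\perp$ be fresh standard Gaussian vectors. Given $\mathcal F$, the probability that $(\beta_B,\|\beta_\perp\|,X\beta)\in\mathcal C$ for some $\beta$ is at most twice the probability that some $(\beta_B,r,y)\in\mathcal C$ satisfies*
$$y=X\beta_B+rP_U^\perp G-\zeta_\perp,\qquad\zeta_\perp\perp U,\qquad\|\zeta_\perp\|_2\le r\|G'\|_2.$$

*Proof.* For compact index sets and continuous $F$, Gordon's inequality [Gor88], in the form of [TOH15], states that
$$\mathbb P\Big(\min\max_f\{f^{\mathsf T}Y\beta_\perp+F\}<c\Big)\le2\,\mathbb P\Big(\min\max_f\{\|\beta_\perp\|G^{\mathsf T}f+\|f\|_2G'^{\mathsf T}\beta_\perp+F\}\le c\Big).$$
Minimize over $(\beta,y)$ with triple in $\mathcal C$ and $y-X\beta_B\perp U$. Maximize over the unit ball of $U^\perp$. Take $F=-f^{\mathsf T}(y-X\beta_B)$ and let $c\downarrow0$. ∎

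To prove a bound for all $\beta$, we may therefore replace $X\beta$ by the *surrogate*
$$X\beta=W-\zeta+o_n(1),\qquad W=\Gamma\beta_B+\|\beta_\perp\|G,\qquad\zeta=J\beta_B+\zeta_\perp.\tag{8}$$
Up to $o_n(1)$, it satisfies
$$\alpha\|\zeta\|_n^2\le\|\beta\|^2,\qquad\alpha\langle\zeta,\psi(\Gamma b)\rangle_n=\langle\beta,b\rangle.\tag{9}$$
The pair $(\Gamma b,W)$ is empirically Gaussian and independent of $(z,w)$, and its covariance is the Gram matrix of $(b,\beta)$. We may also take $B=U=\{0\}$.

For the Hessian in a direction $(a_0,\beta)$, put $V=a_0z+W$. Fix $s'<1/L$ and let $H=s'D/(1+s'D)$. The identity $s'D(V-\zeta)^2+\zeta^2=HV^2+(\zeta-HV)^2/(1-H)$ gives
$$s'\mathcal H_D[a_0,\beta]\ge\langle HV^2\rangle_n-\frac{\|\beta\|^2}\alpha+\lambda s'(a_0^2+\|\beta\|^2)+\Big\langle\frac{(\zeta-HV)^2}{1-H}\Big\rangle_n-o_n(1).\tag{10}$$
For any test vectors $f_j$, the last average is at least $\mathsf M^{\mathsf T}\mathsf N^{-1}\mathsf M$, where
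$$\mathsf M_j=\langle\zeta-HV,f_j\rangle_n,\qquad\mathsf N_{jk}=\langle(1-H)f_jf_k\rangle_n .$$
In our applications, $V^2$ and $f_j^2$ are uniformly integrable and $\mathsf N$ is invertible in the limit. The resulting bound is then uniformly continuous in $D$ for $\|\cdot\|_n$. To show that $\theta$ is $\kappa$-convex for some $\kappa>0$, it thus suffices to show that the limiting bound at $D=\ell''(\mathbf X\theta)$ is positive definite.

### 4.2 Proof of trivialization: Theorem 1

**Lemma 3.** *Let $(m,\rho,s)$ be regular on $\Omega$ at $\alpha_0$, and let $\iota>0$. If $\Delta$ and $|\alpha-\alpha_0|$ are small, then whp in the surrogate model every $(m',\beta)\in\mathcal S_\Delta$ satisfies*
$$|m'-m|+\big|\|\beta\|-\rho\big|+\|\zeta-h_s(m'z+W)\|_n\le\iota.$$
*Consequently, in the true model, the empirical law of $(\mathbf X\theta,z,w)$ is whp within $C\iota$ of the law of $(P_s(mZ+\rho G),Z,w)$ in $W_2$, for all $\theta\in\mathcal S_\Delta$.*

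*Proof.* Put $g'=m'z+W$. For every $s'>0$, we have $\ell(g'-\zeta)+\zeta^2/2s'\ge M_{s'}(g')$. By (9),
$$\hat R_n\ge\Psi_\alpha(m',\|\beta\|,s')-o_n(1).$$
By compactness, finitely many values of $s'$ exclude all points of $\Omega$ outside any given neighborhood of $(m,\rho)$. For $s'=s$, strong convexity of the proximal problem adds $\frac12(s^{-1}-L)\|\zeta-h_s(g')\|_n^2$ to the lower bound. This term must therefore be small. ∎

*Proof of Theorem 1.* Apply Lemma 1 with $q=\rho^2$ and $\psi(\gamma)=h_s(mz+\gamma)$. Put $\theta^*=(m,b)$ and $g=mz+\Gamma b$. Then $\mathbf X\theta^*=P_s(g)+o_n(1)$. By Lemma 1(c) and (3), $\nabla\hat R_n(\theta^*)=o_n(1)$ and $\hat R_n(\theta^*)\to\mathcal R_\star$.

*Convexity.* Use (10) with the single test vector $h_s(g)$. Put $a_1=\langle\beta,b\rangle/\rho$ and $a_2^2=\|\beta\|^2-a_1^2$. The limiting bound has the form
$$\mathcal Q_{s'}(a_0,a_1)+a_2^2\,(\mathbb EH+\lambda s'-1/\alpha),$$
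where $\mathcal Q_{s'}$ is continuous in $s'$ and $\mathcal Q_s=\mathcal Q$. By (3), the last bracket vanishes at $s'=s$, and its derivative there is $(1-\Lambda)/(\alpha s)>0$. Taking $s'$ slightly above $s$ shows that $\theta^*$ is $\kappa$-convex.

*Localization.* Let $(m',\beta)\in\mathcal S_\Delta$ and $g'=m'z+W$. Lemma 3 and (9) give $\langle\beta,b\rangle=\alpha\langle h_s(g'),h_s(g)\rangle_n+O(\iota)$. By (3) and (7),
$$\|\beta-b\|^2=\alpha\|h_s(g')-h_s(g)\|_n^2+O(\iota)\le\Lambda\|\beta-b\|^2+O(\iota).$$
For small $\Delta$, the set $\mathcal S_\Delta$ therefore lies in a ball around $\theta^*$ on which $\hat R_n$ is strongly convex and the constraint $\Omega$ is inactive. All the claims follow. ∎

### 4.3 Proof of the upper bounds in Theorem 2

For a law $\nu$ of $D\in[-L,L_+]$, $s<1/L$, and $H=sD/(1+sD)$, put
$$K_\nu(s)=\alpha\lambda s+\alpha\mathbb E\log(1+sD)-\log(\alpha s)-1,\qquad\Lambda_\nu(s)=\alpha\mathbb EH^2.$$
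Differentiation gives
$$sK_\nu'=\alpha(\mathbb EH+\lambda s)-1,\qquad s^2K_\nu''=1-\Lambda_\nu,\qquad s\Lambda_\nu'=2\alpha\mathbb E[H^2(1-H)].\tag{11}$$

If the empirical law of $D$ tends to $\nu$, the spectral law of $\mathcal H_D$ tends to a law $\mu_\nu$ [SB95]. This convergence is uniform in $D$. Indeed, on $\{\|\mathbf X\|_{\rm op}\le C\sqrt n\}$, normalized Lipschitz spectral statistics are $O(1/n)$-Lipschitz in $\mathbf X$. They concentrate at speed $n^2$, while a sup-norm net of $[-L,L_+]^n$ has size $e^{O(n)}$.

We use two known facts ([SC95] and [MS26, Section 5.1]). Both assume $s<1/L$ and $\Lambda_\nu(s)\le1$.

- **(F1)** If $\mu_\nu$ is supported on $[0,\infty)$, then $\int\log\,d\mu_\nu\le K_\nu(s)$, with equality if $K_\nu'(s)=0$.
- **(F2)** If $\Lambda_\nu(s)=1$, then $\inf\operatorname{supp}\mu_\nu=K_\nu'(s)/\alpha$.

For $\theta=(m,\beta)$, let $\hat\nu$ be the empirical law of $\ell''(\mathbf X\theta)$. Define
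$$\hat s=\frac{\|\beta\|}{\sqrt\alpha\,\|\ell'(\mathbf X\theta)\|_n},\qquad\hat K=K_{\hat\nu}(\hat s),\qquad\hat\Lambda=\Lambda_{\hat\nu}(\hat s),$$
$$\mathsf e(\theta)=|(m,\|\beta\|,\hat s)-\mathsf p(\alpha)|+|\hat\Lambda-\Lambda(\alpha)|+|\hat R_n(\theta)-\mathcal R_\star(\alpha)|.$$

**Lemma 4.** *Let $\iota>0$ and $\chi=(1+\iota)/(24T^2)$. If $\Delta$ and $|\alpha-\alpha_{\rm tr}|$ are small, then whp every local minimizer $\theta\in\mathcal S_\Delta$ has $\mathsf e(\theta)\le\iota$ and*
$$d^{-1}\log\det(\nabla^2\hat R_n(\theta)+I/n)\le\hat K+\chi(\hat\Lambda-1)_+^3+o_n(1).$$

*Proof.* The first claim follows from Lemma 3. For the second, pass to a subsequence along which $(\hat\nu,\hat s)\to(\nu,s)$. The limit is close to its value at the threshold, and $\mu_\nu$ is supported on $[0,\infty)$. The upper limit of the left side is at most $\int\log\,d\mu_\nu$.

If $\Lambda_\nu(s)\le1$, use (F1). Otherwise, since $s\Lambda_\nu'$ is close to $2T$, there is a nearby $s_0<s$ with $\Lambda_\nu(s_0)=1$. By (F2), $K_\nu'(s_0)\ge0$. Integrating $K_\nu''$ twice, we bound $K_\nu(s_0)-K_\nu(s)$, up to a factor close to $1$, by
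$$\frac T3\Big(\frac{\Lambda_\nu(s)-1}{2T}\Big)^3.$$
Now use (F1) at $s_0$. ∎

**Lemma 5.** *Let $\eta=n^{-5}$, and let $\mathsf v_\eta$ be the volume of a ball of radius $\eta$ in $\mathbb R^d$. There are $c,y_0>0$, independent of $\alpha$ near $\alpha_{\rm tr}$, such that for $0\le y\le y_0$, whp over $(z,w)$,*
$$\mathbb E_X\int\mathbf 1\big\{\|\nabla\hat R_n\|\le(1+\tfrac1n)\eta,\ y\le\mathsf e\le y_0\big\}\,e^{d\hat K}\,d\theta\le\mathsf v_\eta\,e^{-cny^2+o(n)}.$$

*Proof.* Fix $\theta$, put $\rho=\|\beta\|$, and restrict $\hat s$ to an interval $[s,s+1/n]$. There are $O(n)$ such intervals. On the event in question, up to $o_n(1)$,
$$\langle z,\ell'\rangle_n=-\lambda m,\qquad\langle X\beta,\ell'\rangle_n=-\lambda\rho^2,\qquad\alpha s^2\|\ell'\|_n^2=\rho^2.\tag{12}$$

Given $X\beta$, the other $d-2$ components of the gradient are i.i.d. $N(0,\|\ell'\|_n^2/n)$. Their small-ball probability, multiplied by the area of the sphere $\|\beta\|=\rho$, is at most $\mathsf v_\eta(e\alpha^2s^2)^{d/2}e^{o(n)}$.

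Let $\mathbb Q$ be the law of $X\beta$ under which $G=(X\beta+s\ell')/\rho$ is standard Gaussian, so that $s\ell'=h_s(mz+\rho G)$. By (12), on the event,
$$\frac{d\mathbb P}{d\mathbb Q}=\exp\Big\{n\Big(\frac1{2\alpha}-\lambda s-\langle\log(1+s\ell'')\rangle_n\Big)+o(n)\Big\}.$$
The product of these two factors is $\mathsf v_\eta e^{-d\hat K+o(n)}$. It remains to bound the $\mathbb Q$-probability of the event.

Consider the three averages in (12), together with $\Lambda_{\hat\nu}(s)$ and $\hat R_n$. Suppose all five are within $u$ of their population values under $\mathbb Q$. The population version of (12) is (3), so $|\nabla\Psi_\alpha(m,\rho,s)|\le Cu+o_n(1)$. The matrix $\nabla^2\Psi_\alpha$ is invertible, and the population values are Lipschitz in $(m,\rho,s)$. Hence $\mathsf e\le Cu+o_n(1)$.

One of the five averages must therefore deviate by at least $y/C-o_n(1)$. Each is Lipschitz in $G$ for $\|\cdot\|_n$ on $\{\|G\|_n\le2\}$, so Gaussian concentration completes the proof. ∎

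Around each local minimizer $\theta$, take the ellipsoid
$$\{\theta':\|(\nabla^2\hat R_n(\theta)+I/n)(\theta'-\theta)\|\le\eta\}.$$
Its radius is at most $n^{-4}$, and its volume is $\mathsf v_\eta/\det(\nabla^2\hat R_n(\theta)+I/n)$. On it, (6) gives $\|\nabla\hat R_n\|\le(1+1/n)\eta$, while $\mathsf e$ and $\hat K$ vary by $o_n(1)$. The ellipsoids of $1/n$-separated minimizers are disjoint.

By Lemmas 4 and 5 and Markov's inequality, the number of such minimizers in $\mathcal S_\Delta$ with $\mathsf e\in[y,y+y']$ is whp at most
$$\exp\{d\chi(\Lambda(\alpha)-1+y+y')_+^3-cny^2+o(n)\}.$$
We may assume $\iota$ is small. Cover $[0,\iota]$ by intervals of arbitrarily small length $y'$.

If $\Lambda(\alpha)<1$, the exponent is negative for every $y>0$. All local minimizers in $\mathcal S_\Delta$ then have risk $\mathcal R_\star+o_n(1)$, and Theorem 1 gives item 1.

If $\Lambda(\alpha)>1$, the largest exponent is $d[\chi(\Lambda-1)^3+O((\Lambda-1)^4)]$. This gives the upper bound in item 2, after decreasing $\iota$. ∎

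### 4.4 Proof of the lower bound in Theorem 2

We construct a center $b$ by AMP for a smoothed loss, and count minimizers near a small sphere around it.

Fix a small $\vartheta>0$. Let $A=\alpha\mathbb E[h''^2]$, evaluated at the threshold. We show in Appendix A.1 that $A>0$. Set
$$\epsilon=\frac{\Lambda(\alpha)-1}{2T(2-\vartheta)},\qquad\tau=\frac{4T\epsilon}A.$$
From now on, $o(\cdot)$ and $O(\cdot)$ with no $n$ in them refer to the limit $\alpha\to\alpha_{\rm tr}$, taken after $n\to\infty$.

#### 4.4.1 The scalar construction

Given parameters $(m,\rho,\bar s,\delta)$, put $q=\rho^2-\tau$, $s=\bar s/(1+\delta)$ and $h=h_s$. Let $\gamma\sim N(0,q)$ and $\xi\sim N(0,1)$ be independent, and let $\bar h(\cdot)=\mathbb E_\xi h(\cdot+\sqrt\tau\xi)$. Define $\bar g$ by $\bar g+\delta\bar h(\bar g)=mZ+\gamma$, and set
$$g=\bar g+\sqrt\tau\xi,\qquad\psi(\gamma)=(1+\delta)\bar h(\bar g),\qquad\varphi(\xi)=\frac{h(g)-\bar h(\bar g)}{\sqrt\tau}.$$
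With $\bar v=mZ+\gamma-\psi$ and $v=P_s(g)$, we have
$$v=\bar v+\sqrt\tau(\xi-\varphi),\qquad s\ell'(v)=\frac\psi{1+\delta}+\sqrt\tau\varphi,\qquad\mathbb E_\xi\varphi=0,\qquad\varphi'=h'(g).\tag{13}$$

Let $\nu$ be the law of $\ell''(v)$. Let $x=\alpha\mathbb E\varphi^2=\sum_{j\ge1}x_j$, where $x_j$ is the contribution of the $j$-th Hermite polynomial in $\xi$. Put
$$k(u)=K_\nu(s(1+u))-K_\nu(s)=\alpha\lambda su+\alpha\mathbb E\log(1+u\varphi')-\log(1+u).$$

**Lemma 6.** *There are $(m,\rho,\bar s)=\mathsf p(\alpha)+o(\epsilon)$ and $\delta=(1-\vartheta)\epsilon+o(\epsilon)$ such that*
$$\mathbb E[Z\psi]+\lambda\bar sm=0,\qquad\mathbb E\psi'+\lambda\bar s=\frac1\alpha,\qquad\alpha\mathbb E\psi^2=q,\qquad\mathbb E[(\xi-\varphi)\varphi]=-\lambda s.\tag{14}$$
*For these parameters, $\alpha\mathbb E\psi'^2<1$, and*
$$x_1=1-2T\epsilon+o(\epsilon),\qquad x_2=2T\epsilon+o(\epsilon),\qquad\sum_{j\ge3}j^2x_j=o(\epsilon),\tag{15}$$
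$$k'(0)=x-1=-T(1-\vartheta^2)\epsilon^2+o(\epsilon^2),\qquad k''(u)=-2T(\epsilon+u)+o(\epsilon+|u|)\quad\text{for }u=o(1).\tag{16}$$

The proof is in Appendix A.1. By (16), for $u=O(\epsilon)$,
$$k'(u)=T[\vartheta^2\epsilon^2-(u+\epsilon)^2]+o(\epsilon^2).$$
So $k'$ has a zero $u_\star=-(1+\vartheta)\epsilon+o(\epsilon)$, at which $k''>0$. Put $s_\star=s(1+u_\star)$ and
$$\Sigma:=k(u_\star)+\tfrac12(x-1-\log x)=\frac{T\epsilon^3}3\big(1-3\vartheta^2-2\vartheta^3+o(1)\big).\tag{17}$$
For small $\vartheta$, this exceeds the claimed lower bound. It suffices to find $e^{d\Sigma-o(n)}$ minimizers.

#### 4.4.2 The first moment

Apply Lemma 1 to $\psi$, and condition on a typical realization of $\mathcal F$. Define $\varphi$ and $\bar v$ coordinatewise, with $\gamma=\Gamma b$. For a unit vector $\sigma\in B^\perp$, let
$$\theta_\sigma=(m,b+\sqrt\tau\sigma),\qquad y=Y\sigma.$$
Define $\xi\in\mathbb R^n$ by $y=\xi-\varphi(\xi)$.

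Let $\mathcal T$ be the set of vectors $\xi$ that satisfy the following, up to a deterministic error $o_n(1)$:

- $\xi$ is empirically standard Gaussian and independent of $(z,w,\Gamma b,\Gamma b')$, in the $W_2$ sense and uniformly over unit vectors $b'\in B$;
- $P_U\xi$, $P_U\varphi$ and $\Gamma^{\mathsf T}\varphi/n$ vanish.

Since $\mathbb E_\xi\varphi=0$ and $\dim U\le\log n$, the error can be chosen so that $\mathcal T$ has Gaussian measure tending to one.

Choose $\eta=\eta_n\to0$, at least $1/\log n$, so that all the errors $o_n(1)$ above are negligible compared with $\eta$. Call $\sigma$ *admissible* if $\xi\in\mathcal T$ and $\|P_\sigma^\perp Y^{\mathsf T}\varphi\|/n\le\eta$.

On $\mathcal T$, by (14), the density of $\xi$ relative to $N(0,I_n)$ is
$$\exp\{d[\alpha\mathbb E\log(1-\varphi')-\alpha\lambda s+x/2]+o(n)\}.$$
Given $y$, the second condition has probability $(e\alpha^2\eta^2/x)^{d/2}e^{o(n)}$. So $\sigma$ is admissible with probability $p_1e^{o(n)}$, where
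$$p_1=(\eta/s)^d\exp\{d[-K_\nu(s)+\tfrac12(x-1-\log x)]\}.\tag{18}$$

Let $\sigma$ be admissible and $\|Y\|_{\rm op}\le C\sqrt n$. By the last equation of (14),
$$\|Y^{\mathsf T}\varphi/n+\lambda s\sigma\|\le(1+o_n(1))\eta.\tag{19}$$
Up to errors negligible compared with $\eta$, we have $\mathbf X\theta_\sigma=\bar v+\sqrt\tau y$ and $X^{\mathsf T}\varphi/n=Y^{\mathsf T}\varphi/n$. Up to such errors, (13) gives
$$s\nabla_\beta\hat R_n(\theta_\sigma)=\frac{X^{\mathsf T}\psi/n+\lambda\bar sb}{1+\delta}+\sqrt\tau\,\big(Y^{\mathsf T}\varphi/n+\lambda s\sigma\big).$$
The first term and $\partial_m\hat R_n$ are negligible, by Lemma 1(c) and (14). Hence
$$\|\nabla\hat R_n(\theta_\sigma)\|\le(1+o_n(1))\sqrt\tau\,\eta/s.\tag{20}$$

**Lemma 7.** *Fix $C_0>0$. There is $\kappa=\kappa(\alpha)>0$ such that, conditionally on $\sigma$ being admissible, whp $\|Y\|_{\rm op}\le C\sqrt n$ and:*

*(a) $\theta_\sigma$ is $\kappa$-convex.*

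*(b) $d^{-1}\log\det\nabla^2\hat R_n(\theta_\sigma)=K_\nu(s_\star)+o_n(1)$.*

*(c) If $\beta\in B^\perp$ is a unit vector, $D\in[-L,L_+]^n$, $\|D-\ell''(\bar v)\|_n\le C_0\sqrt\tau$ and $\mathcal H_D[0,\beta]\le\epsilon$, then $\alpha\|sDX\beta\|_n^2=1+o(1)$.*

The proof is in Appendix A.2. Call an admissible $\sigma$ *good* if these conclusions hold. Let $\mathcal Z$ be the measure of the set of good $\sigma$, under the uniform probability on the unit sphere of $B^\perp$. Then $\mathbb E\mathcal Z=p_1e^{o(n)}$.

We next bound the measure of a single well. For a small $r_0=r_0(\alpha)$ and any good $\sigma$, we claim that the admissible $\sigma'$ with $\|\sigma'-\sigma\|\le r_0$ have measure at most $p_0e^{o(n)}$, where
$$p_0=(\eta/s)^de^{-dK_\nu(s_\star)}=p_1e^{-d\Sigma}.\tag{21}$$
Thicken the set of corresponding points $\theta_{\sigma'}$ by $1/n$ in its $O(\log n)$ normal directions. The resulting volume is the measure in question, times $\tau^{d/2}e^{o(n)}$, times the volume of the unit ball of $\mathbb R^d$. The bound (20) persists on the thickened set. By (a), this set lies within $o_n(1)$ of $\theta_\sigma$, and $\nabla\hat R_n$ is injective on it. By (b) and (6), the Jacobian of $\nabla\hat R_n$ there is $e^{dK_\nu(s_\star)+o(n)}$. Changing variables gives the claim.

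#### 4.4.3 The second moment

**Lemma 8.** *Let $\vartheta$ be small and $\alpha$ close to $\alpha_{\rm tr}$. Uniformly over $t=\langle\sigma^1,\sigma^2\rangle\in[-1/n,\,1-r_0^2/2]$,*
$$(1-t^2)^{d/2}\,\mathbb P(\sigma^1,\sigma^2\text{ good})\le p_1^2\,e^{o(n)}.$$

*Proof.* Negative values of $t$ affect only the errors $o_n(1)$, so we take $t\ge0$. For any pair $(f^1,f^2)$, write $f^\pm=(f^1\pm f^2)/\sqrt{2(1\pm t)}$. Then $y^+$ and $y^-$ are independent standard Gaussian vectors. Let $x_\pm=\alpha\|\varphi^\pm\|_n^2$. For a good pair, (19) and the definition of $\mathcal T$ give, up to $o_n(1)$,
$$\langle y^\pm,\varphi^\pm\rangle_n=-\lambda s,\qquad\langle\varphi^+,\varphi^-\rangle_n=0,\qquad(1+t)x_++(1-t)x_-=2x.\tag{22}$$

*Step 1: $x_\pm$ are close to $1$.* By (13), $\varphi^-=sDy^-$, where $D$ lists the secant slopes of $\ell'$ between $\bar v+\sqrt\tau y^1$ and $\bar v+\sqrt\tau y^2$. Thus $\|D-\ell''(\bar v)\|_n\le C_0\sqrt\tau$. Since $X\sigma^-=y^-+o_n(1)$, (22) gives $\mathcal H_D[0,\sigma^-]=o_n(1)$. By Lemma 7(c), $x_-=1+o(1)$.

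Restrict $x_-$ to one of $O(n)$ intervals of length $1/n$. Choose deterministic $u_\pm=o(1)$ with
$$(1+u_\pm)^2x_\pm=x+o_n(1),\qquad\frac{1+t}{(1+u_+)^2}+\frac{1-t}{(1+u_-)^2}=2.$$
Writing $u=u_-$, we have
$$u_+=-\frac{1-t}{1+t}\,u+O(u^2),\qquad u_++u_-=\frac{2t}{1+t}\,u+O(u^2).\tag{23}$$

*Step 2: change of variables.* Condition on $y^1,y^2$, and project the vectors $Y^{\mathsf T}\varphi^j/n$ orthogonally to both $\sigma^1$ and $\sigma^2$. Both projections have norm at most $\eta$ with probability at most
$$(e\alpha^2\eta^2)^d\,[(1-t^2)x_+x_-]^{-d/2}\,e^{o(n)}.$$

Define $(G^1,G^2)$ by
$$G^\pm=y^\pm+(1+u_\pm)\varphi^\pm=\xi^\pm+u_\pm\varphi^\pm.$$
In each coordinate this is a diffeomorphism of $\mathbb R^2$. Let $\mathbb Q$ be the law under which $G^\pm$ are independent standard Gaussian vectors. By (22),
$$\tfrac12(\|G^\pm\|_n^2-\|y^\pm\|_n^2)=-(1+u_\pm)\lambda s+x/2\alpha+o_n(1).$$
With $H_j=\varphi'(\xi^j)$, the Jacobian of $y\mapsto G$ in one coordinate is
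$$\frac{(F_1+F_2)/2}{(1-H_1)(1-H_2)},\qquad F_1=(1+u_+H_1)(1+u_-H_2),\quad F_2=(1+u_-H_1)(1+u_+H_2).$$
Here $F_1-F_2=(u_+-u_-)(H_1-H_2)$. Since $F_1,F_2$ are close to $1$,
$$\log\frac{F_1+F_2}2\ge\frac12\log(F_1F_2)+\frac{(F_1-F_2)^2}{10}.$$
Each $H_j$ has asymptotically the empirical law of $\varphi'$. Comparing with (18), the chosen interval contributes at most $p_1^2e^{o(n)}\,\mathbb E_{\mathbb Q}[\mathbf 1_{\mathcal A}e^{-d\mathcal D}]$ to the left side of the lemma, where
$$\mathcal D=k(u_+)+k(u_-)+\frac\alpha{10}(u_+-u_-)^2\|H_1-H_2\|_n^2,\qquad\mathcal A=\{\alpha(1+u)^2\|\varphi^-\|_n^2=x+o_n(1)\}.$$
It remains to show that this expectation is at most $e^{o(n)}$.

*Step 3: typical values under $\mathbb Q$.* Let $\tilde H$ be the secant slope of $\varphi$ between $\xi^1$ and $\xi^2$. Then
$$(1+u)\varphi^-=\frac{(1+u)\tilde H}{1+u\tilde H}\,G^-=\big(\tilde H+u\tilde H(1-\tilde H)+O(u^2)\big)G^-.$$
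The slope $\tilde H$ is $O(\sqrt\tau)$-Lipschitz in $(\xi^1,\xi^2)$, and $|\xi^j-G^j|\le C|u|(1+|G^1|+|G^2|)$. So we may evaluate it at $(G^1,G^2)$, at a cost $o(|u|)$. By (15), the limiting mean of $\alpha(1+u)^2\|\varphi^-\|_n^2$ is
$$\sum_jx_j\frac{1-t^j}{1-t}+2Tu+o(|u|)=x+2T(\epsilon t+u)+o(\epsilon t+|u|).\tag{24}$$
Similarly, the limiting mean of $\alpha\|H_1-H_2\|_n^2$ is
$$2\sum_jjx_j(1-t^{j-1})+o(\epsilon)=8T\epsilon(1-t)+o(\epsilon).\tag{25}$$
Coordinates are independent under $\mathbb Q$, with $|\varphi^-|\le C|G^-|$ and $|H_1-H_2|\le C\sqrt\epsilon\,|G^-|$. So Bernstein's inequality applies, with constants independent of $t$, $\epsilon$ and $\vartheta$.

*Step 4: two cases.* Fix a small $\iota_0>0$.

First suppose $|u+\epsilon t|\ge\iota_0(|u|+\epsilon t)$. By (24),
$$\mathbb Q(\mathcal A)\le\exp\{-cn\iota_0^2(|u|+\epsilon t)^2+o(n)\}.$$
By (16) and (23),
$$\mathcal D\ge-C(\epsilon^2t|u|+\epsilon u^2+|u|^3)\ge-o(1)\,(|u|+\epsilon t)^2.$$
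This proves the required bound.

Otherwise $u=-\epsilon t(1+O(\iota_0))$. Put $p=t(1-t)/(1+t)$. By (16) and (23),
$$k(u_+)+k(u_-)=T\epsilon^3\Big[t-p-t^2-p^2+\frac{t^3-p^3}3+O\big(\vartheta^2+\iota_0+o(1)\big)\,t^2\Big].$$
We have
$$t-p-t^2-p^2=\frac{2t^3(1-t)}{(1+t)^2}\ge\frac{t^3(1-t)}2,\qquad t^3-p^3\ge t^2(t-p)\ge t^4.$$
So the bracket is at least $t^2\,[\,t/3-O(\vartheta^2+\iota_0+o(1))\,]$. For $t\ge1/2$, this gives $\mathcal D\ge0$.

For $t\le1/2$, (25) shows that $\alpha\|H_1-H_2\|_n^2\ge2T\epsilon$ outside an event of $\mathbb Q$-probability $e^{-cn}$. That event is negligible, because $\mathcal D\ge-C\epsilon^3$ always. Outside it, since $|u_+-u_-|\ge\epsilon t/2$, the last term of $\mathcal D$ is at least $T\epsilon^3t^2/20$. Hence $\mathcal D\ge0$ when $\vartheta$ and $\iota_0$ are small. ∎

#### 4.4.4 Conclusion

The integral of $\langle\sigma^1,\sigma^2\rangle$ over good pairs is a squared norm, hence non-negative. Pairs with overlap at least $-1/n$ therefore carry at least a fraction $1/(n+1)$ of $\mathcal Z^2$. (Negative overlaps are also discarded geometrically in [BS22].)

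In the range of Lemma 8, the overlap has density $(1-t^2)^{d/2}e^{o(n)}$. Larger overlaps are covered by (21). Thus
$$\mathbb E\mathcal Z^2\le e^{o(n)}(p_0p_1+p_1^2)\le e^{o(n)}(\mathbb E\mathcal Z)^2.$$
By the Paley–Zygmund inequality, $\mathcal Z\ge\mathbb E\mathcal Z/2$ with probability at least $e^{-o(n)}$. On this event, by (21), a maximal $r_0$-separated set of good points has at least $e^{d\Sigma-o(n)}$ elements.

By Gaussian isoperimetry, whp $Y$ is within Frobenius distance $o(\sqrt n)$ of a matrix in this event. Such a perturbation changes $\nabla\hat R_n(\theta)$, $\ell''(\mathbf X\theta)$ and every $\mathcal H_D$ by $o_n(1)$. For the actual data, the corresponding points $\theta_\sigma$ are therefore $\kappa/2$-convex and have gradient $o_n(1)$.

Each of these points lies within $o_n(1)$ of a strongly convex local minimizer, and these minimizers are $\sqrt\tau r_0/2$-separated. Their overlaps and norms tend to $(m,\rho)$, and their risk tends to
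$$\mathbb E\ell(v)+\lambda(m^2+\rho^2)/2=\mathcal R_\star(\alpha)+o(1).$$
So they lie in $\mathcal S_\Delta$ when $\delta_0$ is small. With (17), this completes the proof of Theorem 2. ∎

## Appendix A. Deferred proofs

### A.1 Proof of Lemma 6

*Positivity of $A$.* If $A=0$, then at the threshold $h=\rho h'G+h_0$, where $h'$ and $h_0$ depend only on $(Z,w)$. The equations $\alpha\mathbb Eh^2=\rho^2$ and $\Lambda=1$ force $h_0=0$. Then (4) gives $\mathcal Q(0,1)=0$, which contradicts regularity.

*Expansions.* We work uniformly over $|(m,\rho,\bar s)-\mathsf p(\alpha)|\le\epsilon^{5/4}$ and $\delta\in[0,\epsilon]$. Let $g_0=mZ+\gamma+\sqrt\tau\xi$. By (13), $v+\bar s\ell'(v)=g_0+\delta\sqrt\tau\varphi$. Therefore
$$v=P_{\bar s}(g_0)+O(\epsilon^{3/2}(1+|\xi|)),\qquad\psi+(1+\delta)\sqrt\tau\varphi=h_{\bar s}(g_0)+O(\epsilon^{3/2}(1+|\xi|)).\tag{26}$$
Thus $\Lambda_\nu(\bar s)=\Lambda(\alpha)+o(\epsilon)$, and (11) gives
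$$\Lambda_\nu(s(1+u))=\Lambda(\alpha)+2T(u-\delta)+o(\epsilon+|u|).\tag{27}$$

Next, $\varphi''/\sqrt\tau=h''(g)=s\ell'''(v)(1-h')^3$ converges in $L^2$ to its value at the threshold, which does not depend on $\xi$. To see this, note that $v$ converges and has a uniformly bounded density given $(Z,w)$, and approximate the bounded function $\ell'''$ by continuous ones.

It follows that $x_2=A\tau/2+o(\epsilon)=2T\epsilon+o(\epsilon)$ and $\sum_{j\ge3}j^2x_j=o(\epsilon)$. Since $\sum_jjx_j=\Lambda_\nu(s)$, (27) yields
$$x-1=2T\big((1-\vartheta)\epsilon-\delta\big)+o(\epsilon),\qquad x_1=x-2T\epsilon+o(\epsilon).\tag{28}$$

We have $\psi'=(1+\delta)\bar h'/(1+\delta\bar h')$, $x_1=\alpha\mathbb E\bar h'^2$ and $\alpha\mathbb E\bar h'^3\to1-T$. Expanding in $\delta$,
$$\frac{\alpha(\mathbb E\psi'+\lambda\bar s)-1}{1+\delta}-\alpha\big(\mathbb E[(\xi-\varphi)\varphi]+\lambda s\big)=x-1+\delta(1-x_1)-T\delta^2+o(\epsilon^2).\tag{29}$$

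*Solving the equations.* By (26), Stein's lemma and $x=1+O(\epsilon)$, the following hold up to $O(\epsilon^{3/2})$:
$$\mathbb E[Z\psi]=\mathbb E[Zh_{\bar s}(g_0)],\qquad\mathbb E\psi'=\frac{\mathbb E[\gamma\psi]}q=\mathbb Eh_{\bar s}'(g_0),\qquad\alpha\mathbb E\psi^2=\alpha\mathbb Eh_{\bar s}(g_0)^2-\tau.$$
So the first three equations of (14) take the form $\nabla\Psi_\alpha(m,\rho,\bar s)=O(\epsilon^{3/2})$. Since $\nabla^2\Psi_\alpha$ is invertible, they can be written as $(m,\rho,\bar s)=\mathsf p(\alpha)+o(\epsilon^{5/4})$.

Given these, the fourth equation says that (29) vanishes. By (28), it can be written as $\delta=(1-\vartheta)\epsilon+o(\epsilon)$. All the error terms are continuous in the parameters, so Brouwer's theorem provides a solution.

At this solution, (28) gives (15). Equation (29) gives $1-x=2T\epsilon\delta-T\delta^2+o(\epsilon^2)$, and (14) gives $k'(0)=x-1$. The formula for $k''$ follows from (11) and (27). Finally,
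$$\alpha\mathbb E\psi'^2=x_1+2T\delta+o(\epsilon)=1-2T\vartheta\epsilon+o(\epsilon)<1.\qquad∎$$

### A.2 Proof of Lemma 7

Condition on admissible values of $Y\sigma$ and $Y^{\mathsf T}\varphi$. The rest of $Y$ is standard Gaussian, which gives the norm bound. Put $B'=B+\mathbb R\sigma$ and $U'=U+\mathbb R\varphi$. Up to an error of operator norm $o(\sqrt n)$, $X$ acts on $B'^\perp$ as a standard Gaussian map into $U'^\perp$.

Lemma 2 therefore applies. For $\beta=\beta_B+t\sigma+\beta_\perp$, the surrogate is
$$W=\Gamma\beta_B+t\xi+\|\beta_\perp\|G,\qquad\zeta=J\beta_B+t\varphi+\zeta_\perp.$$
Since $x<1$, (9) and (10) still hold. In addition, $\alpha\langle\zeta,\varphi\rangle_n=xt+o_n(1)$.

**Proof of (a).** Use (10) with $s'=s(1-\epsilon)$ and the test vectors $f_1=\psi+(1+\delta)\sqrt\tau\varphi$ and $f_2=\varphi$. At $D=\ell''(v)$,
$$H=h'-\epsilon h'(1-h')+O(\epsilon^2).$$
Let $\omega=\sqrt q/\rho$, and introduce the independent standard Gaussians
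$$G_1=(\gamma+\sqrt\tau\xi)/\rho,\qquad G_2=\omega(\xi-\sqrt\tau\gamma/q).$$
As $n\to\infty$, $V$ becomes $a_0Z+a_1G_1+a_2G_2+a_3G_3$, with $G_3$ independent of everything else. The coordinates satisfy
$$\|\beta\|^2=a_1^2+a_2^2+a_3^2,\qquad\rho a_1=\langle\beta,b\rangle+\sqrt\tau\,t,\qquad t=\omega a_2+\sqrt\tau a_1/\rho.$$
We show that, as a quadratic form in $(a_0,a_1,\epsilon a_2,\epsilon a_3)$, the lower bound converges as $\alpha\to\alpha_{\rm tr}$ to
$$\mathcal Q(a_0,a_1)+\frac T\alpha\Big[\big(\vartheta^2-4(1-\vartheta)+9\big)(\epsilon a_2)^2+\vartheta^2(\epsilon a_3)^2\Big].\tag{30}$$
This form is positive definite, which proves (a).

*Bulk term.* Both $a_2^2$ and $a_3^2$ carry the coefficient
$$\mathbb EH+\lambda s'-1/\alpha=(1-\epsilon)k'(-\epsilon)/\alpha=T\vartheta^2\epsilon^2/\alpha+o(\epsilon^2).$$
The variable $a_3$ appears nowhere else.

*Cross terms.* By (26), $H$ and $f_1$ are functions of $(Z,w,G_1)$, up to $O(\epsilon^{3/2}(1+|\xi|))$. So $\mathbb E[HZG_2]$, $\mathbb E[HG_1G_2]$ and $\mathbb E[Hf_1G_2]$ are $o(\epsilon)$. Also $\alpha\langle\zeta,f_1\rangle_n\to\rho a_1+O(\epsilon^{3/2})t$. Hence $\mathsf M_1$ converges to the expression that is squared in (4). Since $\varphi\to h'\xi$,
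$$\mathsf N\to\mathrm{diag}\big(\mathbb E[h^2(1-h')],\ T/\alpha\big).$$

*The term $\mathsf M_2=xt/\alpha-\mathbb E[HV\varphi]$.* Its coefficients on $a_0$ and $a_1$ tend to zero. Let $\partial$ denote differentiation in $G_2$, and put $\mathsf j=\bar h'/(1+\delta\bar h')$. Then $\partial\xi=\omega$ and $\partial\gamma=-\omega\sqrt\tau$, so
$$\partial g=\omega\delta\sqrt\tau\,\mathsf j,\qquad\partial\varphi=\omega\,\mathsf j\,(1+\delta h')=\omega\bar h'+O(\epsilon^{3/2}(1+|\xi|)).$$
Integration by parts and (15) give
$$\alpha\mathbb E[HG_2\varphi]=\omega\alpha\mathbb E[H\bar h']+o(\epsilon)=\omega(x_1-T\epsilon)+o(\epsilon)=\omega(1-3T\epsilon)+o(\epsilon).$$
So the coefficient of $a_2$ in $\mathsf M_2$ is $3T\epsilon/\alpha+o(\epsilon)$. This contributes the $9$ in (30).

*The term $\mathbb E[H(G_2^2-1)]$.* View $H$ as a function of $g$, and let $\bar H$ be its Gaussian smoothing with variance $\tau$. The term equals $\omega\delta\sqrt\tau\,\mathbb E[G_2H'\mathsf j]$. Integrate by parts in $\xi$ and $\gamma$, using $d\bar g/d\gamma=1-\delta\mathsf j$. The term becomes
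$$\omega^2\delta\tau\,\mathbb E\Big[\delta\,\mathsf j^2\bar H''-\frac{\bar H'\,\bar h''}{(1+\delta\bar h')^3}\Big].$$
Here $\delta\bar H''=O(\delta/\sqrt\tau)=o(1)$. As in A.1, both $\bar H'$ and $\bar h''$ converge in $L^2$ to $h''$ at the threshold. So the term equals
$$-\delta\tau A/\alpha+o(\epsilon^2)=-4T(1-\vartheta)\epsilon^2/\alpha+o(\epsilon^2).$$
This completes the proof of (30).

**Proof of (b).** Conditionally, $\mathbf X$ is a perturbation of rank $O(\log n)$ of a standard Gaussian matrix. So the spectral law of the Hessian tends to $\mu_\nu$. By (a), its eigenvalues lie in $[\kappa,C]$. Now apply (F1) at $s_\star$.

**Proof of (c).** For $\beta\in B^\perp$, the vector $W$ is empirically standard Gaussian and independent of $(z,w,\Gamma b)$. Use (10) with $s'=s$. By the assumption on $D$, and by (3) and $\Lambda=1$ at the threshold,
$$\langle HW^2\rangle_n+\lambda s-1/\alpha=o(1),\qquad\alpha\|HW\|_n^2=1+o(1).$$
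So $\mathcal H_D[0,\beta]\le\epsilon$ forces $\|\zeta-HW\|_n=o(1)$. Since $sD(1-H)=H$, we get $\|sD(W-\zeta)-HW\|_n=o(1)$. ∎

### A.3 Proof of Theorem 3

Let $g=\rho G-w\sim N(0,\mathsf v)$, where $\mathsf v=\rho^2+\varsigma^2$. In this section $h$ and $v=P_s(g)$ are taken for the scalar Tukey loss. Put $y=g^2/\mathsf v$ and $r=h(g)/g$. For $|g|\le1$,
$$r=\frac{s(1-v^2)^2}{1+s(1-v^2)^2},$$
and $r=0$ otherwise. Thus $0\le r<5/9$, and $r$ is non-increasing in $|g|$. Let $\langle\cdot\rangle$ denote the average under the density proportional to $g\,h(g)\,e^{-y/2}$. By Stein's lemma, (3) becomes
$$1/\alpha=\mathbb E[gh]/\mathsf v,\qquad\varsigma^2=\mathsf v\,(1-\langle r\rangle).\tag{31}$$

**Step 1: $\mathcal Q>0$ at every solution.** Integrate by parts in (4), and use $a^2/b\ge4a-4b$ for $b>0$. This gives
$$\frac{\alpha\mathsf v}{\rho^2}\,\mathcal Q=\langle y-3\rangle+\frac{\langle1+(1-y)r/2\rangle^2}{\langle r-yr^2/3\rangle}\ge\langle F\rangle,\qquad F=1-2r+y\Big(1-2r+\frac43r^2\Big).$$
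The coefficient of $y$ in $F$ is at least $1/4$. We distinguish three cases.

*Case $s\le1$.* Then $r\le1/2$, so $\langle F\rangle>0$.

*Case $\mathsf v\ge1/2$.* On the support we have $y\le2$, so $(1+y)e^{-y/2}\ge1$. Hence $Fe^{-y/2}\ge1-2r$, whatever the sign of $1-2r$. Changing variables to $v$,
$$\int gh\,(1-2r)\,dg=s\int v\ell'\,dv-\frac32s^2\int\ell'^2\,dv=\frac{16s}{105}\Big(1-\frac{8s}{11}\Big)>0.$$

*Case $s>1$ and $\mathsf v<1/2$.* With $u=\sqrt y$, we have $F\ge u^2/4-1/9$. For $u\le1$ we have $|g|<25/32$, so $|v|\le1/2$ and $r\ge9/25$. Therefore
$$\int_0^\infty u^2r\Big(\frac{u^2}4-\frac19\Big)e^{-u^2/2}du\ge\frac9{25}\cdot\frac35\int_{2/3}^1\Big(\frac{u^4}4-\frac{u^2}9\Big)du-\frac59\int_0^{2/3}\Big(\frac{u^2}9-\frac{u^4}4\Big)du .$$
The two integrals on the right equal $253/14580$ and $16/3645$. The right side thus exceeds $0.0037-0.0025>0$.

**Step 2: the curve of solutions.** We have $\partial_{\mathsf v}\langle r\rangle=\mathrm{Cov}(r,g^2)/2\mathsf v^2\le0$. So the second equation of (31) has a unique solution $\mathsf v(s)\in[\varsigma^2,9\varsigma^2/4]$, and the first then determines $\alpha(s)$. Written as integrals over $v\in[-1,1]$, all the expectations are analytic in $(s,\mathsf v)$. Hence $\mathsf v$, $\alpha$ and $\Lambda$ are analytic in $s\in(0,5/4)$.

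By Step 1, $\nabla^2\Psi_\alpha$ is invertible at each solution. So $\alpha(s)$ is locally injective, and therefore strictly monotone. This proves uniqueness.

As $s\to0$, we have $\mathbb Eh'\asymp s$ and $\mathbb Eh'^2=O(s^2)$. So $\alpha\to\infty$ and $\Lambda\to0$. As $s\uparrow5/4$,
$$\Lambda\ge\mathbb Eh'^2=\int_{-1}^1\frac{(s\ell'')^2}{1+s\ell''}\,\frac{e^{-y/2}}{\sqrt{2\pi\mathsf v}}\,dv\to\infty,$$
because $1+\frac54\ell''$ has a double zero at $v^2=3/5$. Thus $\Lambda-1$ changes sign and has finitely many zeros. This gives the statements about $\alpha_{\rm tr}$.

**Step 3: regularity on a ball.** At fixed $s$, the ratio $\mathbb Eh^2/\rho^2=(\mathsf v/\rho^2)\,\mathbb E[G^2r(\sqrt{\mathsf v}G)^2]$ is strictly decreasing in $\rho$. Let $(\rho,s)$ be the solution, and let $0<\rho'<\rho$. Then $\partial_s\Psi_\alpha(\rho',s)<0$, so the supremum defining $\mathcal R_\alpha(\rho')$ is attained in $(0,s)$.

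It follows that $\mathcal R_\alpha$ is smooth on $(0,\rho]$, and that any critical point there solves (3). By uniqueness and Step 1, $\mathcal R_\alpha$ is strictly decreasing on $(0,\rho]$. Also $\mathcal R_\alpha(\rho')\le\mathbb E\ell(\rho'G-w)$, which tends to $\mathcal R_\alpha(0)$ as $\rho'\to0$. Since $\mathcal Q>0$, the solution is regular on $[0,\mathsf A]$ for some $\mathsf A>\rho$. ∎
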